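\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\def\ZZ{{\mathbf Z}}
\def\NN{{\mathbf N}}
\def\QQ{{\mathbf Q}}
\def\RR{{\mathbf R}}
\def\PP{{\mathbf P}}
\def\AAA{{\mathbf A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fra{\mathfrak{a}}
\def\frb{\mathfrak{b}}
\def\frm{\mathfrak{m}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

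\begin{document}

\title[The rate of accumulation of thresholds]{The rate of accumulation of log canonical thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The accumulation points of log canonical thresholds in dimension $n$ are known to be thresholds in dimension $n-1$. We determine the rate of this accumulation. For log canonical pairs with hyperstandard coefficients, a threshold in dimension $n$ with denominator $q$ lies within $O(q^{-2^{n-1}/(2^n-1)})$ of a threshold in dimension $n-1$. The exponent is optimal, and it is attained on smooth varieties. We also show that the set $\cT_n$ of thresholds on smooth $n$-dimensional varieties has $Q^{2-3^{1-n}+o(1)}$ elements of denominator at most $Q$, and that its Minkowski dimension is $1-1/(2\cdot 3^{n-1})$. Finally, every threshold in dimension $n$ is a fixed multiple of the threshold of a monomial ideal in $3n$ variables.
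\end{abstract}

\maketitle

\section{Introduction}

We work with quasi-projective varieties over the complex numbers. Let $\cT_n$ be the set consisting of $0$ and of the log canonical thresholds of nonzero proper ideal sheaves on smooth varieties of dimension $n$. In order to allow singular ambient spaces as well, we fix a positive integer $r$ and put
$$
\Phi:=\Big\{1-\frac{i}{rk}\ \Big|\ i,k\in\ZZ,\ 0\le i\le r,\ k\ge 1\Big\},
$$
$$
\cL_n:=\{0\}\cup\{\lct(X,\Delta;\fra)\mid \dim X\le n,\ 0\ne\fra\subsetneq\cO_X\},
$$
where $(X,\Delta)$ runs over the log canonical pairs with coefficients in $\Phi$. For $r=1$ these are the standard coefficients, and every finite subset of $\QQ\cap[0,1]$ lies in $\Phi$ for a suitable $r$. We have $\cT_n\subseteq\cL_n\subseteq\QQ\cap[0,n]$ and $\cL_0=\{0\}$. The usual thresholds of effective $\QQ$-Cartier Weil divisors on these pairs form the set $\cL_n\cap[0,1]$. We write $q(c)$ for the denominator of a rational number $c$ in lowest terms.

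The accumulation points of these sets are known. De Fernex and Musta\c{t}\u{a} \cite{dFM} proved that $\cT_n$ is closed, and that the limits of its strictly decreasing sequences are exactly the elements of $\cT_{n-1}$. Koll\'ar \cite{Kol2} treated arbitrary sequences, and de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM} showed that there are no strictly increasing ones. For log canonical pairs, the accumulation theorem is due to McKernan and Prokhorov \cite{MP} in dimension three. Hacon, McKernan and Xu \cite{HMX} proved it, together with the ascending chain condition, in all dimensions.

Along a bounded sequence of distinct rational numbers the denominators tend to infinity. The accumulation theorem therefore says that a threshold with a large denominator is close to a threshold from lower dimension, but it does not say how close. The nearest result in this direction that we know is due to Liu, Meng and Xie \cite{LMX}. They show that if $c_0$ is an accumulation point which is not itself a limit of other accumulation points, then the thresholds near $c_0$ have the form $c_0+a/b$ with $a$ bounded. The bound and the neighborhood depend on $c_0$. For surfaces, explicit information on gaps can be found in \cite{HS}.

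Our main result gives the optimal rate, uniformly over the whole set of thresholds. Put
$$
\theta_n:=\frac{2^{n-1}}{2^n-1},
$$
so that $\theta_1=1$, $\theta_2=2/3$, $\theta_3=4/7$, and $\theta_n>1/2$ for all $n$.

\begin{theorem}\label{thm_rate}
For every $n\ge 1$ there is a constant $C$, depending only on $n$ and $r$, such that for every $c\in\cL_n$ there is $c'\in\cL_{n-1}$ with
$$
0\le c-c'\le C\cdot q(c)^{-\theta_n}.
$$
The exponent is optimal: for some $\epsilon>0$, infinitely many $c\in\cT_n\cap[0,1]$ have distance at least $\epsilon\cdot q(c)^{-\theta_n}$ from $\cL_{n-1}$.
\end{theorem}

We deduce this from an inequality that involves all lower dimensions at once. For a real number $x\ge0$, let
$$
d_j(x):=\inf\{x-c'\mid c'\in\cL_j,\ c'\le x\}.
$$

\begin{theorem}\label{thm_product}
For every $n\ge1$ there is a constant $C_n$, depending only on $n$ and $r$, such that
$$
q(c)\cdot d_0(c)\,d_1(c)\cdots d_{n-1}(c)\le C_n\quad\text{for all } c\in\cL_n.
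$$
\end{theorem}

For our coefficient sets this contains the theorem of \cite{LMX} (see Remark~\ref{rem_local}). It also gives a quantitative form of the ascending chain condition.

\begin{corollary}\label{cor_gap}
For every $n\ge 0$ there is $\kappa_n>0$, depending only on $n$ and $r$, such that $x-c\ge\kappa_n\, q(x)^{-2^n}$ whenever $c\in\cL_n$ and $x>c$ is rational.
\end{corollary}

Theorem~\ref{thm_product} is precise enough to determine the size of $\cT_n$. Let $\cM_n\subseteq\cT_n$ consist of $0$ and of the thresholds of monomial ideals in $n$ variables. Recall that a bounded subset of $\RR$ has \emph{Minkowski dimension} $s$ if the least number of intervals of length $\epsilon$ that cover it is $\epsilon^{-s+o(1)}$ as $\epsilon\to0$.

\begin{theorem}\label{thm_count}
For every $n\ge1$ we have
$$
\#\{c\in\cT_n\mid q(c)\le Q\}=Q^{\,2-3^{1-n}+o(1)}\quad\text{as } Q\to\infty,
$$
and the Minkowski dimension of $\cT_n$ is $1-\frac{1}{2\cdot3^{n-1}}$. The same holds for every set $\cS$ with $\cM_n\cap[0,1]\subseteq\cS\subseteq\cL_n$.
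\end{theorem}

Koll\'ar \cite[\S2]{Kol2} raised the possibility that all thresholds of hypersurfaces in $\AAA^n$ arise from Newton polyhedra. We show that all thresholds are monomial, even those on singular varieties, if a bounded increase in the number of variables is allowed.

\begin{theorem}\label{thm_monomial}
For every $n\ge1$ there is a positive integer $N$, depending only on $n$ and $r$, such that $\cL_n\subseteq N\cdot\cM_{3n}\subseteq\cM_{3nN}$.
\end{theorem}

Here is the idea of the proof of Theorem~\ref{thm_product}. Following \cite{Xu,LX}, we pass to the cone over a divisor that computes $c$. The denominator of $c$ is bounded by a multiple of the volume of this cone. The volume is in turn bounded by a multiple of $1/(\mu_1\cdots\mu_n)$, where $\mu_1\ge\dots\ge\mu_n$ are the Harder--Narasimhan slopes of a logarithmic tangent bundle. Estimates of this kind, proved by means of jets, appear in \cite{LZ,BY}. By \cite{BM,CP2}, the terms of the Harder--Narasimhan filtration are algebraic foliations. The main point is that a leaf of dimension $j$ produces an element of $\cL_j$ at distance at most $\mu_{j+1}+\dots+\mu_n$ below $c$.

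The results have two limitations. First, the constants are not explicit, because we use the lower bound for volumes from \cite{HMX}. In particular, we do not obtain an independent proof of the theorems of that paper. Second, the leaves may be singular even if the original variety is smooth. For $c\in\cT_n$ and $n\ge4$, we do not prove that the number $c'$ in Theorem~\ref{thm_rate} can be chosen in $\cT_{n-1}$ (see Remark~\ref{rem_smooth}).

In \S2 we collect several ways of producing elements of $\cL_n$. Theorem~\ref{thm_product} is proved in \S3, and Theorem~\ref{thm_rate} and Corollary~\ref{cor_gap} in \S4. The proofs of Theorems~\ref{thm_count} and \ref{thm_monomial} are in \S5.

\section{Thresholds on log canonical pairs and on cones}

We abbreviate log canonical by lc, and use klt, plt and dlt in the usual sense. All boundaries have rational coefficients. If $\Lambda$ is a linear system and $t\ge0$ is rational, then $t\Lambda$ stands for $t$ times the average of a large number of general members of $\Lambda$. This defines $\lct(X,\Delta;\Lambda)\in[0,\infty]$. The local threshold at a not necessarily closed point $x$ is denoted by $\lct_x$.

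Every lc pair has a crepant $\QQ$-factorial dlt model on which the exceptional divisors have coefficient $1$ (see \cite[\S3.3]{HMX}). Applying \cite[Theorem~18.22]{Ketal} on this model gives $\cL_n\subseteq[0,n]$.

The set $\Phi$ satisfies the descending chain condition. It is closed under sums that do not exceed $1$, and under the maps $b\mapsto 1-(1-b)/k$. By Shokurov's formula for the different (see \cite[\S16]{Ketal} or \cite[\S4]{HMX}), adjunction on lc pairs therefore preserves the property of having coefficients in $\Phi$.

\begin{lemma}\label{lem_lower}
Let $(X,\Delta)$ be an lc pair of dimension $n$ with coefficients in $\Phi$, and let $\fra$ be a nonzero ideal vanishing at a point $x$. If $x$ is not closed, or if $x\in\lfloor\Delta\rfloor$, then $\lct_x(X,\Delta;\fra)\in\cL_{n-1}$.
\end{lemma}

\begin{proof}
Call this number $c$. We may assume that $c>0$ and, after shrinking $X$, that $c=\lct(X,\Delta;\fra)$. If $x$ is not closed, then a general hyperplane section meets $\overline{\{x\}}$. By restricting a log resolution, we see that the threshold on this section is again $c$.

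Suppose that $x$ lies on a component $S$ of $\lfloor\Delta\rfloor$. Since $c>0$, the ideal $\fra$ does not vanish along $S$. By adjunction and its inversion \cite{Kaw}, $c$ is the threshold of the pull-back of $\fra$ to the normalization of $S$, with the different as boundary.
\end{proof}

\begin{lemma}\label{lem_greedy}
If $c\in\cL_j$ and $k$ is a positive integer, then $c+\frac1k\in\cL_{j+1}$. Consequently, for every $x\ge0$ we have
\begin{equation}\label{eq_greedy}
d_{j+1}(x)\le\frac{d_j(x)^2}{1+d_j(x)}.
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is clear for $c=0$. Otherwise write $c=\lct(X,\Delta;\fra)$, and consider $\fra+(z^k)$ on $(X\times\AAA^1,\Delta\times\AAA^1)$. On the product of a log resolution with $\AAA^1$, this ideal is locally of the form $(\prod y_i^{m_i},z^k)$. If $A_i$ is the log discrepancy of $(y_i=0)$, then the local threshold is
$$
\min_{w_i\ge0,\ \omega>0}\ \frac{\sum A_iw_i+\omega}{\min\{\sum m_iw_i,\,k\omega\}}=\min_{m_i>0}\frac{A_i}{m_i}+\frac1k.
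$$
This proves the first assertion. For the second, we may assume that $x\notin\cL_j$. If $c\in\cL_j$ and $d=x-c>0$, take $k=\lceil1/d\rceil$. Then $0\le d-\frac1k\le d^2/(1+d)$, and we take the infimum over $c$.
\end{proof}

We next recall some facts on orbifold cones; see \cite{Kol1} and \cite[\S2]{LX}. Let $E$ be a normal projective variety of positive dimension, and let $L$ be an ample $\QQ$-divisor on $E$. For a prime divisor $P$, let $k_P$ be the denominator of its coefficient in $L$. We put
$$
\Delta_L:=\sum_P\Big(1-\frac1{k_P}\Big)P,\qquad R:=\bigoplus_{i\ge0}H^0(E,\lfloor iL\rfloor),\qquad Z:=\Proj R[s],
$$
where $\deg s=1$. The variety $Z$ is normal, and $S=(s=0)$ is an ample $\QQ$-Cartier prime divisor with $S^{\dim Z}=L^{\dim E}$. Its complement is the affine cone $Z^\circ=\Spec R$, with vertex $o$.

Let $\rho\colon Z\smallsetminus\{o\}\to E$ be the projection. For a $\QQ$-divisor $G$ on $E$ we write $G_Z$ for the closure of $\rho^*G$. Then $P_Z$ is $k_P$ times a prime divisor, and a nonzero $\phi\in R_m$ defines the member $(\dv\phi+mL)_Z$ of $|mS|$.

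The grading defines a partial resolution of $Z$ with one exceptional divisor $S_0$, lying over $o$. Locally over $E$, this partial resolution is a quotient of $E^\sharp\times\PP^1$, where $E^\sharp\to E$ is the index one cover of $L$. The quotient map is \'etale in codimension one, and $S_0$ and $S$ are the images of $E^\sharp\times\{0\}$ and $E^\sharp\times\{\infty\}$. It follows that if $G\ge0$ and $K_E+\Delta_L+G\sim_\QQ-aL$, then:
\begin{enumerate}
\item[a)] $K_Z+S+G_Z\sim_\QQ-aS$, and $S_0$ has log discrepancy $a$ with respect to $(Z,S+G_Z)$.
\item[b)] $(Z,S+G_Z)$ is lc at a point $z\ne o$ if and only if $(E,\Delta_L+G)$ is lc at $\rho(z)$.
\item[c)] $(Z,S+G_Z)$ is lc at $o$ if and only if $a\ge0$ and $(E,\Delta_L+G)$ is lc.
\end{enumerate}

\begin{lemma}\label{lem_cone}
With the above notation, suppose that $(E,\Delta_L+B)$ is lc, that $B_Z$ has coefficients in $\Phi$, and that $K_E+\Delta_L+B\sim_\QQ-aL$ with $a>0$. Let $V\subseteq R_m$ be a nonzero subspace, with $m\ge1$. Let $\Lambda$ be the system of the divisors $\dv\phi+mL$ for $0\ne\phi\in V$, and put $\ell=\lct(E,\Delta_L+B;\Lambda)$.
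\begin{enumerate}
\item[i)] If $\ell<\infty$, then $\ell\in\cL_{\dim E}$.
\item[ii)] If $\lfloor B_Z\rfloor\ne0$, then $\min\{a/m,\ell\}\in\cL_{\dim E}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\frb\subset R$ be the ideal generated by $V$, viewed on the lc pair $(Z^\circ,B_Z)$. We apply b) and c) to $G=B+t\Lambda$, with $a-tm$ in place of $a$. By b), if $\ell<\infty$ then $\ell$ is the threshold of $\frb$ at the generic point of some fiber of $\rho$. By c), the threshold of $\frb$ at $o$ is $\min\{a/m,\ell\}$. Since every component of $B_Z$ contains $o$, both assertions follow from Lemma~\ref{lem_lower}.
\end{proof}

The following proposition produces thresholds from global data. It is a variant for ideals of the passage from numerically trivial pairs to thresholds in \cite{MP} and \cite[\S11]{HMX}.

\begin{proposition}\label{prop_psef}
Let $(W,\Gamma)$ be a projective log smooth pair of dimension $j\ge1$ with coefficients in $\Phi$. Let $|M|$ be a base point free linear system having a member supported on $\lfloor\Gamma\rfloor$. Suppose that $0\le t<c$ are rational numbers such that $K_W+\Gamma+cM$ is pseudo-effective, but $K_W+\Gamma+tM$ is not. Then $\cL_j\cap[t,c]\ne\emptyset$.
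\end{proposition}

\begin{proof}
We run the minimal model program for the dlt pair $(W,\Gamma+t|M|)$, with scaling of an ample divisor. It ends with a Mori fiber space $W'\to T$. Indeed, adding a small multiple of the ample divisor reduces this to the klt case, which is \cite[Corollary~1.3.3]{BCHM}.

Let $\Gamma'$ and $M'$ be the push-forwards of $\Gamma$ and $M$. The divisor $K_{W'}+\Gamma'+tM'$ is anti-ample over $T$, while $K_{W'}+\Gamma'+cM'$ is pseudo-effective. As the relative Picard number is one, $M'$ is ample over $T$, and there is a rational $a\in(t,c]$ such that $K_{W'}+\Gamma'+aM'$ is numerically trivial over $T$. By the contraction theorem, it is $\QQ$-linearly trivial over $T$.

Let $E$ be a general fiber, $B=\Gamma'|_E$ and $L=M'|_E$. Then $L$ is integral, so $\Delta_L=0$, and $K_E+B\sim_\QQ-aL$. The transform of $|M|$ restricts to a linear system $\Lambda\subseteq|L|$ such that $(E,B+t\Lambda)$ is lc. One member of $\Lambda$ is supported on $\lfloor B\rfloor$, and $L$ is ample, so $\lfloor B\rfloor\ne0$. Lemma~\ref{lem_cone}~ii), with $m=1$, gives an element $\min\{a,\ell\}$ of $\cL_{\dim E}\subseteq\cL_j$. It lies in $[t,c]$ because $\ell\ge t$.
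\end{proof}

\section{Denominators of thresholds via foliations}

In this section we prove Theorem~\ref{thm_product}. From now on, the constants implied by the notation $O(\cdot)$ depend only on $n$ and $r$. We begin by attaching to a threshold a projective variety whose volume controls the denominator.

\begin{proposition}\label{prop_model}
Let $n\ge2$ and $c\in\cL_n\smallsetminus\cL_{n-1}$. There are a projective log smooth pair $(Y,\Gamma)$ of dimension $n$ with coefficients in $\Phi$, a divisor $M$, and a nef and big $\QQ$-divisor $H$ on $Y$, such that:
\begin{enumerate}
\item[i)] $|M|$ is base point free and has a member supported on $\lfloor\Gamma\rfloor$.
\item[ii)] $K_Y+\Gamma+cM$ is pseudo-effective.
\item[iii)] $(K_Y+\Gamma+cM)\cdot H^{n-1}=0$ and $M\cdot H^{n-1}=H^n$.
\item[iv)] $q(c)=O(H^n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a klt germ of bounded index.} Write $c=\lct_x(X,\Delta;\fra)$, where $(X,\Delta)$ is dlt of dimension $n$ and $x$ is a closed point. By Lemma~\ref{lem_lower} we have $x\notin\lfloor\Delta\rfloor$, so the pair is klt near $x$.

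Choose a positive integer $N$ and a rational function $g$ such that $Nr(K_X+\Delta)=\dv g$ near $x$, and normalize $X$ in the field obtained by adjoining an $N$-th root of $g$. The pull-back of $r(K_X+\Delta)$ is then Cartier. Over a prime divisor with coefficient $1-\frac{i}{rk}$ in $\Delta$, the ramification index is $k/\gcd(i,k)$. The crepant pull-back of the boundary thus has coefficient $1-\frac{i}{r\gcd(i,k)}$ there, which lies in $\frac1r\ZZ\cap[0,1)$. Finite crepant covers preserve thresholds and the klt property. We may therefore assume that $r(K_X+\Delta)$ is Cartier.

\emph{Step 2: a divisor computing the threshold.} By Lemma~\ref{lem_lower}, a divisor computing $\lct_x(X,\Delta;\fra)$ has center $x$. Hence the threshold does not change if we add a high power of $\frm_x$ to $\fra$, and we may assume that $\fra$ is $\frm_x$-primary.

The threshold of such an ideal on a klt germ is computed by a Koll\'ar component (see the proof of \cite[Lemma~1]{Xu}, and \cite[\S2]{LX}). That is, there is a projective birational morphism $X'\to X$ whose exceptional locus is a prime divisor $E$ over $x$, such that $-E$ is $\QQ$-Cartier and relatively ample, the pair $(X',\Delta'+E)$ is plt, and $c=A/m$. Here $\Delta'$ is the strict transform of $\Delta$, the number $A>0$ is the log discrepancy of $E$ with respect to $(X,\Delta)$, and $m=\ord_E(\fra)$. Since $rA$ is an integer, we have
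\begin{equation}\label{eq_qm}
q(c)\le rm.
\end{equation}

Fix a rational function $h$ with $\ord_E(h)=1$. Then $L=(\dv h-E)|_E$ is an ample $\QQ$-divisor on the normal projective variety $E$. At the generic point of a prime divisor $P\subset E$, the variety $X'$ has a cyclic quotient singularity whose class group is generated by $E$. Its order is therefore the denominator $k_P$ of $L$ along $P$. By the formula for the different \cite[\S16]{Ketal},
$$
(K_{X'}+\Delta'+E)|_E=K_E+\Delta_L+B\sim_\QQ-AL,\qquad B=\sum_P\frac{b_P}{k_P}P,
$$
where $b_P\in\frac1r\ZZ\cap[0,1)$. We use the notation of \S2 for the cone over $(E,L)$. Both $\Delta_L+B$ and $B_Z$ have coefficients in $\Phi$.

The functions $(f/h^m)|_E$, for $f\in\fra$, form a nonzero subspace $V\subseteq R_m$. The associated system $\Lambda$ consists of the divisors $(\dv f-mE)|_E$, for those $f\in\fra$ with $\ord_E(f)=m$. Since $E$ computes $c$, adjunction shows that $(E,\Delta_L+B+c\Lambda)$ is lc. By Lemma~\ref{lem_cone}~i), the threshold of $\Lambda$ cannot be equal to $c$. Thus $(E,\Delta_L+B+c^+\Lambda)$ is lc for some rational $c^+$ with $c<c^+<n+1$.

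\emph{Step 3: a lower bound for the volume.} Let $\pi\colon E'\to E$ be a log resolution of $\Delta_L+B$ and $\Lambda$. Write $\pi^*\Lambda=\Lambda'+F$, where $\Lambda'$ is base point free and $F$ is an effective $\QQ$-divisor. Let $\Xi_0$ be the boundary on $E'$ that has coefficient $1$ along the exceptional divisors and the components of $F$, and that agrees with $\Delta_L+B$ along all other divisors. Put $\Xi=\Xi_0+D_1+\dots+D_{n+1}$, with $D_i\in\Lambda'$ general. The pair $(E',\Xi)$ is log smooth, with coefficients in $\Phi$.

By the choice of $c^+$, we have
$$
K_{E'}+\Xi_0\ge\pi^*(K_E+\Delta_L+B)+c^+F.
$$
It follows that $K_{E'}+\Xi-(c^+-c)m\,\pi^*L$ is $\QQ$-linearly equivalent to an effective divisor, so $K_{E'}+\Xi$ is big. By \cite[Theorem~1.3]{HMX}, the positive log canonical volumes of projective lc pairs of fixed dimension, with coefficients in a fixed set satisfying the descending chain condition, are bounded away from zero. Hence $\vol(K_{E'}+\Xi)\ge v$, for some $v>0$ depending only on $n$ and $r$.

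On the other hand, the coefficient of $P$ in $\pi_*F$ is an integral multiple of $1/k_P$. Therefore $\pi_*\Xi_0\le\Delta_L+B+\pi_*F$, and $(n+1)mL-(K_E+\pi_*\Xi)$ is $\QQ$-linearly equivalent to an effective divisor. We get
\begin{equation}\label{eq_vol}
v\le\vol(K_{E'}+\Xi)\le(n+1)^{n-1}m^{n-1}L^{n-1}.
\end{equation}

\emph{Step 4: the projective model.} Let $\Lambda^+\subseteq|mS|$ be the linear system on $Z$ spanned by $V$ and $s^m$. It has no fixed component. By properties a)--c) in \S2, the pair $(Z,S+B_Z+c\Lambda_Z)$ is lc, and its log canonical divisor is $\QQ$-linearly trivial. The same then holds for the larger system $\Lambda^+$.

Let $\nu\colon Y\to Z$ be a log resolution of $S+B_Z$ and $\Lambda^+$. We take $\Gamma$ to be the strict transform of $S+B_Z$ plus the reduced exceptional divisor, $M$ to be the moving part of $\nu^*\Lambda^+$, and $H=\nu^*(mS)$. The section $s^m$ gives i). Both $K_Y+\Gamma+cM$ and $H-M$ are $\QQ$-linearly equivalent to effective exceptional divisors, which gives ii) and iii). Finally $H^n=m^nL^{n-1}$, so iv) follows from (\ref{eq_qm}) and (\ref{eq_vol}).
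\end{proof}

Let $\alpha$ be a movable curve class on a smooth projective variety $Y$, and put $\deg\cG=c_1(\cG)\cdot\alpha$. Harder--Narasimhan filtrations exist for this degree, and reflexive tensor products of semistable sheaves are semistable, as are their symmetric and exterior powers (see \cite{GKP} and \cite[\S2]{CP2}). By the \emph{slopes} of a torsion-free sheaf we mean the slopes of its Harder--Narasimhan quotients, each repeated according to the rank.

The next lemma is a version of the jet estimates in \cite{LZ} and \cite[Proposition~3.3]{BY}. We include the proof, since we need it for a subsheaf of the tangent bundle and a movable class.

\begin{lemma}\label{lem_jets}
Let $\cE\subseteq T_Y$ be a locally free subsheaf of rank $n=\dim Y$, whose slopes $\mu_1,\dots,\mu_n$ are all positive. If $H$ is a $\QQ$-divisor with $H\cdot\alpha=1$, then $\vol(H)\cdot\mu_1\cdots\mu_n\le2^{n+1}$.
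\end{lemma}

\begin{proof}
Take $k>0$ such that $kH$ is integral, and put $U=H^0(Y,kH)$. Let $\cK_i\subseteq U\otimes\cO_Y$ be the kernel of the map to the bundle of jets of order $<i$ of $\cO_Y(kH)$. We have $\cK_0=U\otimes\cO_Y$ and $\cK_i=0$ for $i\gg0$. There are inclusions
$$
\cK_i/\cK_{i+1}\subseteq(\Sym^i\Omega_Y)(kH)\subseteq(\Sym^i\cE^\vee)(kH).
$$
The slopes of the last sheaf are the numbers $k-\langle u,\mu\rangle$, where $u\in\NN^n$ has coordinate sum $i$ and $\mu=(\mu_1,\dots,\mu_n)$. The degree of a subsheaf of rank $e$ is at most the sum of the $e$ largest slopes. Summing over $i$, we obtain a subset $I\subset\NN^n$ with $\dim U$ elements such that
$$
0=\deg\cK_0\le\sum_{u\in I}\big(k-\langle u,\mu\rangle\big).
$$
At least half of the elements of $I$ must then satisfy $\langle u,\mu\rangle\le2k$. Hence
$$
\dim U\le\frac{2\,(2k)^n}{n!\,\mu_1\cdots\mu_n}+o(k^n),
$$
which proves the lemma.
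\end{proof}

We will use two results of Campana and P\u{a}un. The first is \cite[Theorem~1.1]{CP2}, which extends \cite{BM}. The second is \cite[Theorem~2.11]{CP1}, applied on a suitable birational model and pushed forward; see also \cite[\S3]{CP2} and \cite{Sch}.

\begin{theorem}[\cite{CP1,CP2}]\label{thm_CP}
Let $\cF\subseteq T_Y$ be a foliation on a smooth projective variety, and let $K_\cF=-c_1(\cF)$.
\begin{enumerate}
\item[i)] If all slopes of $\cF$ with respect to some movable class are positive, then the leaves of $\cF$ are algebraic.
\item[ii)] Suppose that $\cF$ is induced by a surjective morphism $Y\to T$ with connected fibers, and let $(Y,\Gamma)$ be a log smooth pair with coefficients in $[0,1]$. If $K_Y+\Gamma$ is pseudo-effective on a very general fiber, then $K_\cF+\Gamma^{\rm hor}$ is pseudo-effective, where $\Gamma^{\rm hor}$ is the part of $\Gamma$ that dominates $T$.
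\end{enumerate}
\end{theorem}

We now return to the setting of Proposition~\ref{prop_model}. Put
$$
\alpha=H^{n-1}/H^n,\qquad\Theta=\lfloor\Gamma\rfloor,\qquad b=(\Gamma-\Theta)\cdot\alpha\ge0,
$$
and let $\mu_1\ge\dots\ge\mu_n$ be the slopes of $\cE=T_Y(-\log\Theta)$. By part iii) of that proposition, we have $M\cdot\alpha=H\cdot\alpha=1$ and
\begin{equation}\label{eq_sum}
\mu_1+\dots+\mu_n=c+b.
\end{equation}
The key step is the following relation between these slopes and the thresholds in lower dimension.

\begin{proposition}\label{prop_leaves}
If $1\le j<n$ and $\mu_j>\max\{0,\mu_{j+1}\}$, then
$$
d_j(c)\le\max\{0,\ \mu_{j+1}+\dots+\mu_n\}.
$$
\end{proposition}

\begin{proof}
Put $\delta=\mu_{j+1}+\dots+\mu_n$. Since $d_j(c)\le c$, we may assume that $\delta<c$. It is enough to show that $\cL_j$ meets $[t,c]$ for every rational $t$ with $0\le t<\min\{c,c-\delta\}$.

Let $\cG\subset\cE$ be the term of rank $j$ in the Harder--Narasimhan filtration. By (\ref{eq_sum}), we have $\deg\cG=c+b-\delta$. The sheaf $\cE$ is closed under the Lie bracket, and the induced $\cO_Y$-linear map $\wedge^2\cG\to\cE/\cG$ vanishes, since $2\mu_j>\mu_{j+1}$. Therefore the saturation $\cF$ of $\cG$ in $T_Y$ is a foliation.

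Every nonzero torsion-free quotient of $\cF$ contains a quotient of $\cG$ of the same rank, so it has positive degree. By Theorem~\ref{thm_CP}~i), the foliation $\cF$ is algebraic. We can thus find a log resolution $Y'\to Y$ of $(Y,\Gamma)$ on which $\cF$ is induced by a morphism $Y'\to T$ with connected fibers onto a smooth projective variety. Let $\Gamma'$ be the strict transform of $\Gamma$ plus the reduced exceptional divisor, and let $M'$ be the pull-back of $M$. Since $(Y,\Gamma)$ is lc, $K_{Y'}+\Gamma'+cM'$ is still pseudo-effective.

Let $W$ be a very general fiber, and let $\Gamma_W$ and $M_W$ be the restrictions of $\Gamma'$ and $M'$. Then $(W,\Gamma_W)$ is log smooth of dimension $j$, and $K_W+\Gamma_W+cM_W$ is pseudo-effective. Moreover, $|M_W|$ is base point free and has a member supported on $\lfloor\Gamma_W\rfloor$. By Proposition~\ref{prop_psef}, it remains to show that $K_W+\Gamma_W+tM_W$ is not pseudo-effective.

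Suppose that it is. We apply Theorem~\ref{thm_CP}~ii) to $(Y',\Gamma'+t|M'|)$ and push forward to $Y$. This shows that $K_\cF+\Gamma^{\rm hor}+tM$ is pseudo-effective, and hence
$$
\deg\cF-\Theta^{\rm hor}\cdot\alpha\le b+t.
$$
At a general point of a component of $\Theta^{\rm hor}$, the foliation $\cF$ contains a vector field transverse to $\Theta$, so $\cG\ne\cF$ there. It follows that $c_1(\cF)-c_1(\cG)-\Theta^{\rm hor}$ is effective. We conclude that $c+b-\delta=\deg\cG\le b+t$, contrary to the choice of $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_product}]
The elements of $\cL_1$ have the form $i/(rk)$ with $0\le i\le r$, so we may take $C_1=r$. Let $n\ge2$. We may assume that $d_{n-1}(c)>0$. In particular $c\notin\cL_{n-1}$, and the above constructions apply.

By (\ref{eq_sum}) we have $\mu_1>0$. If $\mu_n\le0$, let $j$ be the last index with $\mu_j>0$. Proposition~\ref{prop_leaves} gives $d_{n-1}(c)\le d_j(c)=0$, a contradiction. Hence all slopes are positive.

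Given $1\le i\le n$, let $j<i$ be the number of slopes that are larger than $\mu_i$. Then
$$
d_{i-1}(c)\le d_j(c)\le\mu_{j+1}+\dots+\mu_n\le n\mu_i.
$$
The middle inequality is Proposition~\ref{prop_leaves} if $j\ge1$, and it follows from (\ref{eq_sum}) if $j=0$. By Lemma~\ref{lem_jets},
$$
d_0(c)\cdots d_{n-1}(c)\le n^n\mu_1\cdots\mu_n\le\frac{2^{n+1}n^n}{H^n}.
$$
Since $q(c)=O(H^n)$, the theorem follows.
\end{proof}

\section{The rate of accumulation}

For $x\ge0$ we put $P_j(x)=d_0(x)\cdots d_{j-1}(x)$, with $P_0(x)=1$. By (\ref{eq_greedy}) we have $d_i(x)\ge d_{i+1}(x)^{1/2}$. Therefore, for $j\ge1$,
\begin{equation}\label{eq_P}
P_{j-1}(x)\ge d_{j-1}(x)^{1-2^{1-j}}\quad\text{and}\quad P_j(x)\ge d_{j-1}(x)^{2-2^{1-j}}.
\end{equation}
We first prove the statement on gaps, which we need in order to see that the exponent $\theta_n$ is optimal.

\begin{proof}[Proof of Corollary~\ref{cor_gap}]
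We use induction on $n$, starting with $\kappa_0=1$. Let $b=q(x)$. If $x-c\ge\frac12\kappa_jb^{-2^j}$ for some $j<n$, then we have a bound of the required form. Otherwise the induction hypothesis gives $d_j(c)\ge\frac12\kappa_jb^{-2^j}$ for all $j<n$. Theorem~\ref{thm_product} then yields $q(c)=O(b^{2^n-1})$, and we conclude since $x-c\ge1/(b\,q(c))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_rate}]
Since $1/\theta_n=2-2^{1-n}$, Theorem~\ref{thm_product} and (\ref{eq_P}) give
\begin{equation}\label{eq_rate}
d_{n-1}(c)\le\big(C_n/q(c)\big)^{\theta_n}\quad\text{for all }c\in\cL_n.
\end{equation}
In particular, every accumulation point of $\cL_n$ lies in the closure of $\cL_{n-1}$. By induction, all the sets $\cL_n$ are closed. The infimum defining $d_{n-1}(c)$ is thus attained, and (\ref{eq_rate}) is the first assertion.

For the second one, we modify the examples built from Sylvester's sequence in \cite[\S1]{Kol2}. Given a large integer $a$, define recursively $a_i=a\,a_1\cdots a_{i-1}+1$, and put $A=a\,a_1\cdots a_{n-1}$. The $a_i$ are pairwise coprime, $A\ge a^{2^{n-1}}$, and
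$$
\frac1{a_1}+\dots+\frac1{a_{n-1}}=\frac1a-\frac1A.
$$
Let $\eta=\frac14\min\{1,\kappa_{n-1}\}$. By the prime number theorem, there is a prime $p$ with $(1+\eta)A\le p\le(1+2\eta)A$. The ideal $(x_1^{a_1},\dots,x_{n-1}^{a_{n-1}},x_n^p)$ has threshold $c=\frac1a-\frac1A+\frac1p$, and
$$
\frac{\eta}{2A}\le\frac1a-c\le\frac{2\eta}{A}.
$$
By Corollary~\ref{cor_gap}, the set $\cL_{n-1}$ does not meet the interval $(\frac1a-\frac{4\eta}A,\frac1a)$. The distance from $c$ to $\cL_{n-1}$ is therefore at least $\eta/(2A)$. On the other hand,
$$
q(c)=a_1\cdots a_{n-1}p\ge A^2/a\ge A^{2-2^{1-n}},
$$
so $1/A\ge q(c)^{-\theta_n}$. We may take $\epsilon=\eta/2$. Since $0<c<1/a$, we obtain infinitely many thresholds as $a$ varies.
\end{proof}

\begin{remark}\label{rem_local}
The rate is better near accumulation points of low order. Let $1\le k<n$ and $c_0\in\cL_{n-k}\smallsetminus\cL_{n-k-1}$. Near $c_0$, the functions $d_j$ with $j<n-k$ are bounded away from zero. The above argument then bounds $d_{n-1}(c)$ by a constant times $q(c)^{-\theta_k}$, for $c\in\cL_n$ near $c_0$.

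Suppose that $k=1$. Then $c_0$ is isolated in $\cL_{n-1}$, and by Corollary~\ref{cor_gap} every $c\in\cL_n$ near $c_0$ satisfies $c\ge c_0$. Hence $d_{n-1}(c)=c-c_0$, and the numerator of $c-c_0$ is bounded. This is the statement from \cite{LMX} recalled in the Introduction.
\end{remark}

\begin{remark}\label{rem_smooth}
Let $r=1$. Then $\cL_1=\cT_1$ and $\cL_2=\cT_2$. Indeed, by Step~1 in the proof of Proposition~\ref{prop_model}, an element of $\cL_2\smallsetminus\cL_1$ is a threshold on a Du Val singularity, and such a singularity has a smooth crepant cover. For $n\le3$, Theorems~\ref{thm_rate} and \ref{thm_product} thus hold with each $\cL_j$ replaced by $\cT_j$. We do not know whether this remains true for $n\ge4$.
\end{remark}

We record a consequence of Theorem~\ref{thm_product} for the next section. For $x\in[0,n]$ and $0\le j\le n$, let $c_j(x)=x-d_j(x)$ be the largest element of $\cL_j$ that does not exceed $x$.

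\begin{lemma}\label{lem_approx}
We have $q(c_j(x))\cdot P_j(x)=O(1)$.
\end{lemma}

\begin{proof}
This is clear for $j=0$. For $i<j$ we have $c_i(x)\le c_j(x)\le x$, so (\ref{eq_greedy}) gives
$$
d_i(c_j(x))=d_i(x)-d_j(x)\ge d_i(x)-d_{i+1}(x)\ge\frac{d_i(x)}{n+1}.
$$
We now apply Theorem~\ref{thm_product} to $c_j(x)\in\cL_j$.
\end{proof}

\section{Comparison with thresholds of monomial ideals}

We first prove the upper bounds in Theorem~\ref{thm_count}, and then construct enough monomial ideals to match them. Put $\beta_j=3^{1-j}$. We will repeatedly use the fact that distinct fractions with denominators at most $Q$ differ by at least $Q^{-2}$.

\begin{proposition}\label{prop_upper}
For $Q\ge1$, the set $\cL_n$ has $O(Q^{2-\beta_n})$ elements of denominator at most $Q$, and it can be covered by $O(Q^{2-\beta_n})$ intervals of length $Q^{-2}$.
\end{proposition}

\begin{proof}
Let $\Sigma_j(Q)=\{x\in[0,n]\mid P_j(x)\le1/Q\}$. For $1\le j\le n$ we consider the following two assertions, each of them for all $Q\ge1$.
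\begin{enumerate}
\item[$(A_j)$] $\Sigma_j(Q)$ can be covered by $O(Q^{2-\beta_j})$ intervals of length $Q^{-2}$.
\item[$(B_j)$] $\cL_j$ has $O(Q^{2-\beta_j})$ elements of denominator at most $Q$.
\end{enumerate}
Assertion $(A_1)$ holds since $\Sigma_1(Q)=[0,1/Q]$. Note that $(A_j)$ implies the same bound for $\Sigma_j(Q/(2C_j))$, by subdividing the intervals.

We show that $(A_j)$ implies $(B_j)$. By Theorem~\ref{thm_product}, the elements $c\in\cL_j$ with $Q/2<q(c)\le Q$ lie in $\Sigma_j(Q/(2C_j))$. An interval of length $Q^{-2}$ contains at most two of them. Summing over $Q,Q/2,Q/4,\dots$ gives $(B_j)$.

Next we deduce $(A_{j+1})$ from $(A_j)$ and $(B_j)$. The set $\Sigma_j(Q^{1/3})$ is covered by $O(Q^{(2-\beta_j)/3})$ intervals of length $Q^{-2/3}$, hence by $O(Q^{2-\beta_j/3})$ intervals of length $Q^{-2}$. If $x\in\Sigma_{j+1}(Q)\smallsetminus\Sigma_j(Q^{1/3})$, let $R\ge1$ be the least power of $2$ with $P_j(x)\ge1/R$. Then $R\le2Q^{1/3}$ and
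$$
0\le x-c_j(x)=\frac{P_{j+1}(x)}{P_j(x)}\le\frac RQ.
$$
By Lemma~\ref{lem_approx} we have $q(c_j(x))=O(R)$, so $(B_j)$ leaves $O(R^{2-\beta_j})$ possibilities for $c_j(x)$. The points $x$ with a given value of $R$ are therefore covered by $O(R^{3-\beta_j}Q)$ intervals of length $Q^{-2}$. The sum over $R$ is $O(Q^{2-\beta_j/3})$, which proves $(A_{j+1})$.

The first assertion of the proposition is $(B_n)$. The second follows from $(A_n)$ and $(B_n)$, since every $c\in\cL_n$ with $q(c)>Q$ lies in $\Sigma_n(Q/(2C_n))$.
\end{proof}

We will use the following consequence of Howald's formula \cite{How}.
\begin{enumerate}
\item[$(*)$] Let $w\in\RR_{\ge0}^n$, and let $u_1,\dots,u_l\in\NN^n$ satisfy $\langle u_i,w\rangle=1$. If $(1,\dots,1)$ is a nonnegative linear combination of the $u_i$, then the ideal $(x^{u_1},\dots,x^{u_l})$ has threshold $w_1+\dots+w_n$.
\end{enumerate}

We define sets $G_k$ of fractions recursively. Let $G_1=\{1/q\mid q\ge1\}$. A reduced fraction $p'/q'$ belongs to $G_{k+1}$ if there are a reduced fraction $p/q\in G_k$ and integers $g$ and $h$ such that
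\begin{equation}\label{eq_G}
p'q-pq'=gh,\qquad 1\le g,h\le q,\qquad q'\ge q^2.
\end{equation}

\begin{lemma}\label{lem_G}
For every $n\ge1$ there is a positive integer $N$ such that $\frac1N G_n\subseteq\cM_n\cap[0,1]$.
\end{lemma}

\begin{proof}
We claim that for every reduced $p/q\in G_k$ there are a $k\times k$ matrix $U$ with entries in $\NN$, and column vectors $w,\lambda\in\frac1q\ZZ_{>0}^k$, with the following properties. The vectors $b=Uw$ and $a=U^t\lambda$ have positive integer entries, each of them has coordinate sum at most $2^{k-1}$, and $\lambda^tUw=p/q$. For $k=1$ we take $U=(q)$ and $w=\lambda=1/q$.

Suppose that such data are given for $p/q$, and that (\ref{eq_G}) holds. Choose integers $x$ and $y$ with $xp\equiv-g$ and $yp\equiv-h$ modulo $q$. Reducing (\ref{eq_G}) modulo $q$ gives
\begin{equation}\label{eq_cong}
q'\equiv-xyp\equiv gy\equiv hx\pmod q.
\end{equation}
Let $\sigma,\tau\in[0,1)^k$ be the fractional parts of $x\lambda$ and $yw$, respectively. We put
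$$
U'=\begin{pmatrix}U&U\tau\\ \sigma^tU&\sigma^tU\tau+\frac{q'}q\end{pmatrix},\quad
w'=\begin{pmatrix}w-\frac g{q'}\tau\\[2pt] \frac g{q'}\end{pmatrix},\quad
\lambda'=\begin{pmatrix}\lambda-\frac h{q'}\sigma\\[2pt] \frac h{q'}\end{pmatrix}.
$$
Since $a$ and $b$ are integral, so are $U\tau$ and $\sigma^tU$, and $\sigma^tU\tau\equiv xyp/q$ modulo $\ZZ$. By (\ref{eq_cong}), the entries of $U'$ lie in $\NN$. The same congruences show that $q'w'$ and $q'\lambda'$ are integral. The entries of $w'$ and $\lambda'$ are positive, because $g/q'$ and $h/q'$ are at most $1/q$.

A direct computation gives
$$
U'w'=\begin{pmatrix}b\\ \langle\sigma,b\rangle+\frac gq\end{pmatrix},\qquad
(U')^t\lambda'=\begin{pmatrix}a\\ \langle\tau,a\rangle+\frac hq\end{pmatrix},
$$
and $(\lambda')^tU'w'=\frac pq+\frac{gh}{qq'}=\frac{p'}{q'}$. We have $\langle\sigma,b\rangle\equiv xp/q\equiv-g/q$ modulo $\ZZ$. The last entry of $U'w'$ is thus a positive integer, and it is less than $1+\sum b_i$. The same argument applies to $(U')^t\lambda'$, which proves the claim.

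Now let $k=n$ and $D=(2^{n-1})!$. The vectors $u_i=\big(D^2U_{ij}/(b_ia_j)\big)_j$ lie in $\NN^n$. Each of them has scalar product $1$ with $(a_jw_j/D^2)_j$, and $\sum_i(b_i\lambda_i/D^2)u_i=(1,\dots,1)$. By $(*)$, we get $p/(qD^2)\in\cM_n$. Replacing the ideal by its $n$-th power, we see that we may take $N=nD^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_count}]
Let $\gamma_k(Q)$ be the number of elements of $G_k$ with denominator in $(Q/2,Q]$. We show by induction that $\gamma_k(Q)\ge Q^{2-\beta_k-o(1)}$. This is clear for $k=1$.

Put $R=(Q/4)^{1/3}$, and fix a reduced $p/q\in G_k$ with $R/2<q\le R$. An integer $e$ has $e^{o(1)}$ divisors, so the products $e=gh$ with $1\le g,h\le q$ take at least $R^{2-o(1)}$ values. Choose integers $p_0,q_0$ with $p_0q-pq_0=1$. The integer solutions of $p'q-pq'=e$ are
$$
(p',q')=e\,(p_0,q_0)+t\,(p,q),\qquad t\in\ZZ,
$$
and $p'$ and $q'$ are coprime if and only if $t$ and $e$ are.

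The condition $Q/2<q'\le Q$ implies $q'\ge q^2$. It says that $t$ lies in a certain half-open interval of length $Q/(2q)\ge2R^2\ge2e$. Since Euler's function satisfies $\varphi(e)\ge e^{1-o(1)}$, this interval contains at least $R^{2-o(1)}$ integers prime to $e$. Thus $p/q$ gives rise to at least $R^{4-o(1)}$ distinct elements $p'/q'$ of $G_{k+1}$.

Each of these elements satisfies
$$
0<\frac{p'}{q'}-\frac pq\le\frac q{q'}<R^{-2},
$$
so it determines $p/q$. Therefore
$$
\gamma_{k+1}(Q)\ge\gamma_k(R)\,R^{4-o(1)}\ge R^{6-\beta_k-o(1)}=Q^{2-\beta_{k+1}-o(1)},
$$
which completes the induction.

By Lemma~\ref{lem_G}, the set $\cM_n\cap[0,1]$ has at least $Q^{2-\beta_n-o(1)}$ elements of denominator at most $Q$. An interval of length $Q^{-2}$ contains at most two of them. Together with Proposition~\ref{prop_upper}, this gives both assertions of the theorem, for every set between $\cM_n\cap[0,1]$ and $\cL_n$.
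\end{proof}

For Theorem~\ref{thm_monomial} we need one more construction.

\begin{lemma}\label{lem_three}
Let $e$ be a positive rational number with $q(e)\,e^3\le K$. Then $e/N\in\cM_3$ for every integer $N\ge6\sqrt K$.
\end{lemma}

\begin{proof}
Write $e=p/q$ in lowest terms, so that $\sqrt p\le\sqrt K/e$. Put $h=\lfloor\sqrt p/3\rfloor$ and $v=(h,\,h+1,\,p-2h-1)\in\NN^3$. We can write $p-2h-1=xh+y(h+1)$, with integers $0\le x\le h$ and $|y|\le3\sqrt p$. The vectors $(h+1,-h,0)$ and $(x,y,-1)$ are linearly independent and orthogonal to $v$, and their entries are at most $3\sqrt p$ in absolute value.

The plane $\langle u,v\rangle=Nq$ contains a lattice point, since $h$ and $h+1$ are coprime. It is therefore tiled by lattice parallelograms spanned by these two vectors. One of them contains the point $\frac Ne(1,1,1)$. The coordinates of its vertices are at least $N/e-6\sqrt p\ge0$. We apply $(*)$ to these vertices, with $w=v/(Nq)$.
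\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_monomial}]
Given $c\in\cL_n$, write $c=e_1+\dots+e_n$, where $e_j=c_j(c)-c_{j-1}(c)\ge0$. Suppose that $e_j>0$, and let $d=d_{j-1}(c)$, so that $e_j\le d\le n$. By Lemma~\ref{lem_approx} and (\ref{eq_P}),
$$
q(e_j)\le q(c_j(c))\,q(c_{j-1}(c))=O\big(d^{-3+2^{2-j}}\big)=O(e_j^{-3}).
$$
Lemma~\ref{lem_three} gives an integer $N$, depending only on $n$ and $r$, such that $e_j/N\in\cM_3$ for all $j$. The threshold of a sum of monomial ideals in disjoint sets of variables is the sum of their thresholds. Hence $c/N\in\cM_{3n}$, and for the same reason $N\cdot\cM_{3n}\subseteq\cM_{3nN}$.
\end{proof}

\begin{remark}
By Theorem~\ref{thm_count}, the number $3n$ in the inclusion $\cL_n\subseteq N\cdot\cM_{3n}$ cannot be replaced by anything smaller than $n$. We do not know whether it can be replaced by $n$.
\end{remark}

\end{document}
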